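\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ri}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\p}{\varpi}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\End}{\operatorname{End}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title{On uniform admissibility for reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
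Let $G$ be a connected reductive group of absolute rank $r$ over a finite extension of $\mathbf{Q}_p$ whose residue field has $q$ elements. We show that the largest dimension of the space of vectors fixed by the $\ell$-th congruence subgroup, over all irreducible representations of $G$, has order of magnitude $q^{\ell(\dim G-r)/2}$. We also prove the bound on supports of supercuspidal matrix coefficients formulated by Finis, Lapid and M\"uller. Nothing is assumed about $p$ or about the ramification of $G$. The proofs divide the types of a fixed open compact subgroup into new and old ones, much as local newform theory divides fixed vectors.
\end{abstract}

\maketitle

\section*{Introduction}

When automorphic forms are counted in the level aspect, one has to estimate the number of vectors fixed by a congruence subgroup in a representation of a $p$-adic group. The representation varies with the level, so the estimate must be uniform in the representation. The basic result of this kind is due to Bernstein.

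Let $F$ be a finite extension of $\mathbf{Q}_p$, with ring of integers $\ri$, uniformizer $\p$ and residue field of order $q$. Let $G\subset \mathrm{GL}_n(F)$ be the group of $F$-points of a connected reductive group of absolute rank $r$. Put
\[
\delta=\frac{\dim G-r}{2},\qquad K(\ell)=G\cap(1+\p^\ell M_n(\ri)),\quad \ell\ge1 .
\]
All representations are smooth and complex.

\begin{thm}[Uniform admissibility \cite{Be}]
For each $\ell$, the supremum
\[
N(\ell)=\sup_\pi\,\dim \pi^{K(\ell)}
\]
over all irreducible representations $\pi$ of $G$ is finite.
\end{thm}

Bernstein's proof bounds $N(\ell)$ by a large power of $q^\ell$, and leaves open how fast $N(\ell)$ really grows. For a fixed $\pi$, the character expansion of Howe \cite{Ho1} and Harish-Chandra \cite{HC2} gives $\dim\pi^{K(\ell)}=O(q^{\ell\delta})$, but with a constant depending on $\pi$. See \cite{MS,HV} for more on a fixed representation. For $\mathrm{GL}_n$, Dalal, Gerbelli-Gauthier and Marshall \cite{DGM} recently obtained a uniform bound whose exponent is essentially the Gelfand--Kirillov dimension of $\pi$. We know of no uniform bound with the correct exponent for general groups. Our first result determines the order of $N(\ell)$ for every $G$.

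\begin{thm}[Sharp uniform admissibility]\label{thm:A}
There is a constant $C>0$ such that
\[
C^{-1}q^{\ell\delta}\le N(\ell)\le Cq^{\ell\delta}\qquad\text{for all }\ell\ge1 .
\]
\end{thm}

The exponent cannot be replaced by the Gelfand--Kirillov dimension in general. For anisotropic $G$ that dimension is always zero.

A second uniformity problem was raised by Finis, Lapid and M\"uller \cite{FLM}. They formulated statement (i) below as the input for their bounds on the degrees of intertwining operators. They proved it when all supercuspidal representations are compactly induced. This covers $\mathrm{GL}_n$ \cite{BK}, classical groups for odd $p$ \cite{St}, and tame groups when $p$ does not divide the order of the Weyl group \cite{Yu,Fi}. To our knowledge the general case has remained open. Write $\|g\|$ for the larger of the operator norms of $\Ad g$ and $\Ad g^{-1}$, with respect to a fixed norm on the Lie algebra.

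\begin{thm}[Supercuspidal representations]\label{thm:B}
\leavevmode

(i) There is a constant $c$ with the following property. For all $\ell\ge1$, every $K(\ell)$-bi-invariant matrix coefficient of an irreducible supercuspidal representation of $G$ is supported in $\{g\mid \|g\|\le q^{c\ell}\}$.

(ii) Let $G$ be semisimple. There is a compact subset of $G$ which contains the support of some non-zero matrix coefficient of each irreducible supercuspidal representation.

(iii) Let $G$ be semisimple. The number of irreducible supercuspidal representations with non-zero $K(\ell)$-fixed vectors is $O(q^{\ell r})$.
\end{thm}

Our strategy resembles local newform theory \cite{Ca,RS}, in the form given by Miyauchi \cite{Mi} for $\mathrm{U}(2,1)$. There, a fixed vector with one extra invariance property is the translate, by an element of a split torus, of a vector of lower level. At the lowest level one has multiplicity one. In one case Miyauchi obtains this from the Hecke algebra of a character $\psi_\beta$, which lives on the centralizer of $\beta$. Level lowering then bounds the dimensions at all higher levels.

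We work with the irreducible representations, or \emph{types}, of one small open compact subgroup. Each type has a level, and is either new or old. The normalized multiplicity of an old type in $\pi$ is an average of normalized multiplicities of types of lower level, reached by a torus element. A new type has uniformly bounded multiplicity, because its Hecke algebra lives on a centralizer. Miyauchi's Kirillov model is not available for a general group. Our main tool is Howe's orbit method \cite{Ho2}.

Several ingredients have earlier sources. Moving a coset in the Lie algebra to cosets of smaller size is the method of Howe \cite{Ho1} and Harish-Chandra \cite{HC2}, refined by DeBacker \cite{DB}. Moy and Prasad \cite{MP} used Kempf's theorem to produce minimal $K$-types. The characters in section~\ref{sec:hecke} are crude versions of those of Adler \cite{Ad} and Yu \cite{Yu}, and the last step of that section is Bernstein's argument. What we add is a notion of level for which these tools work at every $p$, with losses that do not depend on the representation.

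The paper is arranged as follows. Section~\ref{sec:pre} recalls the orbit method. In section~\ref{sec:new} we define new types and describe them. Section~\ref{sec:lower} lowers the level of old types, and section~\ref{sec:hecke} treats the Hecke algebras. The main theorems are proved in section~\ref{sec:main}.

Our constants depend on $F$ and are not explicit, because they come from compactness arguments. We use that $F$ has characteristic zero. Theorem~\ref{thm:B}~(ii) is a weak form of the conjecture that all supercuspidal representations are compactly induced. We do not prove that conjecture.

\section{Preliminaries}\label{sec:pre}

Here we fix notation and express multiplicities of types by a function on the Lie algebra. \emph{Until subsection~\ref{sub:red}, $G$ is semisimple.} We write $a\ll b$ if $a\le Cb$ with $C$ depending only on $G$ and on data that have been fixed. We write $a\asymp b$ if $a\ll b\ll a$.

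Extend the normalized absolute value of $F$ to $\overline F$. Let $\psi$ be a character of $F$ trivial on $\ri$ and not on $\p^{-1}\ri$. Let $\langle\ ,\ \rangle$ be the Killing form of $\g=\operatorname{Lie}G$, and abbreviate $\Ad(g)X$ to $gX$. For an $\ri$-lattice $\Gamma\subset\g$, put $\Gamma^\perp=\{X\mid\langle X,\Gamma\rangle\subset\ri\}$.

\subsection{Lattices}
The exponential map is defined on a $G$-invariant neighborhood of $0$ and commutes with conjugation. Call a lattice $\Gamma$ in this neighborhood \emph{small} if $[\Gamma,\Gamma]\subset\p^b\Gamma$. Here $b\geq1$ is fixed so large that
\begin{equation}\label{eq:fact}
\p^{b(j-1)}/j!\in\p\ri\qquad(j\ge2),
\end{equation}
and that the following standard consequences of the Campbell--Hausdorff formula hold. For small $\Gamma$, the set $\exp\Gamma$ is an open compact subgroup. The map $\exp:\Gamma\to\exp\Gamma$ is a bijection preserving suitable fixed Haar measures, and
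\begin{equation}\label{eq:bch}
\log(\exp x\exp y)\in x+y+\tfrac12[x,y]+[\Gamma,\Gamma]\qquad(x,y\in\Gamma).
\end{equation}
A lattice is \emph{graded} by a split torus if it is the sum of its intersections with the weight spaces. If a small $\Gamma$ is graded by a cocharacter, with positive, zero and negative parts $\Gamma_+,\Gamma_0,\Gamma_-$, then $\exp\Gamma=\exp\Gamma_+\exp\Gamma_0\exp\Gamma_-$.

We need two facts from Bruhat--Tits theory \cite{BT}. Let $M$ be a connected reductive group with maximal split torus $A$. Let $K_M$ be the parahoric subgroup of a special vertex in the apartment of $A$. First, the Cartan decomposition $M=K_MZ_M(A)K_M$ and the Iwasawa decomposition hold. Second, each rational representation of $M$ has a $K_M$-stable lattice graded by $A$. Indeed, any lattice stable under the parahoric group scheme will do, since this scheme contains the split $\ri$-torus with generic fibre $A$.

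Fix such a pair $(S,K)$ for $G$, and a $K$-stable lattice $L\subset\g$ graded by $S$. We scale $L$ so that $\frac12L$ is small, and further if necessary so that Theorem~\ref{thm:howe} applies. Put
\[
K_\ell=\exp(\p^\ell L)\quad(\ell\ge0),\qquad K^*=\exp(\tfrac12L),\qquad\Lambda=L^\perp .
\]
The $K_\ell$ are normalized by $K$, and $[L,\Lambda]\subset\p^b\Lambda$. We normalize the measure on $\g$ by $\vol\Lambda=1$. The lattice $L$ defines norms on $\g$, on its exterior powers, and on their endomorphism algebras.

For $X\in\g$ define
\[
H(X)=\max_{j\ge0}\|{\textstyle\bigwedge^j}\ad X\|,\qquad
\Delta(X)=\prod_a\max(1,|a|)^{1/2},
\]
where $a$ runs over the eigenvalues of $\ad X$, with multiplicity. We call $H(X)$ the \emph{level} of $X$. The level is $K$-invariant, and $\Delta$ is $G$-invariant. Since the norm of an operator bounds its eigenvalues,
\begin{equation}\label{eq:weyl}
\Delta(X)^2\le H(X).
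\end{equation}

\subsection{Types}
By a \emph{type} we mean an irreducible representation of $K_0$. The group $K^*$ normalizes $K_0$, and equals it when $p$ is odd.

\begin{thm}[Howe \cite{Ho2}; see {\cite[\S17]{HC2}}]\label{thm:howe}
There is a bijection between the $K^*$-orbits $\Omega$ in $\g/\Lambda$ and the $K^*$-orbits $\mathbf d$ of classes of types, such that
\begin{equation}\label{eq:howe}
\sum_{\sigma\in\mathbf d}\dim\sigma\cdot\tr\sigma(\exp z)=\sum_{X\in\Omega}\psi(\langle X,z\rangle)\qquad(z\in L).
\end{equation}
\end{thm}

For $X\in\g$, let $\sigma_X$ be any member of the orbit $\mathbf d$ attached to the orbit of $X+\Lambda$. Let $\pi$ be an irreducible, hence admissible, representation of $G$. The multiplicity $[\pi:\sigma_X]$ does not depend on the choice of $\sigma_X$. Put
\[
m_\pi(X)=\frac1{\vol L}\tr\int_L\psi(-\langle X,z\rangle)\,\pi(\exp z)\,dz .
\]

\begin{defn}
A real function $f$ on $\g$ is \emph{balanced} if it is invariant under $\Ad K_0$ and under translation by $\Lambda$, and if for all $X\in\g$ and $g\in G$
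\[
\int_{X+\Lambda+g\Lambda}f(X')\,dX'=\int_{X+\Lambda+g\Lambda}f(g^{-1}X')\,dX' .
\]
\end{defn}

\begin{lem}\label{lem:m}
Let $\pi$ be an irreducible representation of $G$.

(i) $m_\pi(X)=[\pi:\sigma_X]/\dim\sigma_X$, and $\dim\sigma_X\asymp H(X)^{1/2}$.

(ii) $\dim\pi^{K_\ell}=\int_{\p^{-\ell}\Lambda}m_\pi(X)\,dX$.

(iii) The function $m_\pi$ is balanced.

(iv) If $m_\pi(X)\ne0$ and $m_\pi(X')\ne0$, then some element of $X+\Lambda$ is $G$-conjugate to an element of $X'+\Lambda$.
\end{lem}

\begin{proof}
(i) The function $m_\pi$ is constant on each $\Omega$. By (\ref{eq:howe}),
\[
|\Omega|\,m_\pi(X)=|\mathbf d|\,[\pi:\sigma_X]\dim\sigma_X,\qquad|\Omega|=|\mathbf d|(\dim\sigma_X)^2 .
\]
This gives the first formula. For $z\in L$, the operator $\sum_{j\ge1}(\ad z)^{j-1}/j!$ is an automorphism of $\Lambda$ by (\ref{eq:fact}). Hence $\exp z$ fixes $X+\Lambda$ if and only if $[z,X]\in\Lambda$. The index in $L$ of the lattice of such $z$ is $\asymp H(X)$, by the theory of elementary divisors. Since $[K^*:K_0]$ is finite, $|\Omega|\asymp H(X)$ and $|\mathbf d|\ll1$.

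(ii), (iii) For a lattice $\Gamma\subset L$, orthogonality of characters gives
\[
\int_{X+\Gamma^\perp}m_\pi=\frac1{\vol\Gamma}\tr\int_\Gamma\psi(-\langle X,z\rangle)\,\pi(\exp z)\,dz .
\]
Taking $X=0$ and $\Gamma=\p^\ell L$ proves (ii). Now take $\Gamma=L\cap gL$, so that $\Gamma^\perp=\Lambda+g\Lambda$. Then $g^{-1}\Gamma\subset L$, and the right side is unchanged when $(X,\Gamma)$ is replaced by $(g^{-1}X,g^{-1}\Gamma)$. This proves (iii).

(iv) Since $\pi$ is irreducible, there is $g\in G$ such that $\sigma_X$ and the $g$-conjugate of $\sigma_{X'}$ have a common constituent on $K_0\cap gK_0g^{-1}$. They then have one on the subgroup $\exp(L\cap gL)$. So the two corresponding functions (\ref{eq:howe}) have a positive inner product on this subgroup. Hence an element of the orbit of $X+\Lambda$ and the $g$-conjugate of an element of the orbit of $X'+\Lambda$ are congruent modulo $\Lambda+g\Lambda$.
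\end{proof}

\section{New types}\label{sec:new}

By (\ref{eq:weyl}), conjugation cannot lower the level of $X$ below $\Delta(X)^2$. In this section we describe the elements whose level is close to this bound.

\begin{defn}
Let $c\ge1$. An element $X\in\g$ is \emph{$c$-new} if $H(X)\le c\,\Delta(X)^2$.
\end{defn}

A \emph{twisted Levi subgroup} is an $F$-subgroup $M$ which becomes a Levi subgroup over $\overline F$. We allow $M=G$. We write $\m$ for its Lie algebra, $\z$ for the center of $\m$, and $\q$ for the orthogonal complement of $\m$.

\begin{prop}\label{prop:structure}
Let $(X_i)$ be a sequence of $c$-new elements. After passing to a subsequence and replacing each $X_i$ by a $K_0$-conjugate, there is a twisted Levi subgroup $M$ such that
\[
X_i=\beta_i+Y_i,\qquad\beta_i\in\z,\quad Y_i\in\m,
\]
where $(Y_i)$ is bounded and all eigenvalues of $\ad\beta_i$ on $\q$ tend to infinity. Moreover $|\det(\ad\beta_i|\q)|\asymp\Delta(X_i)^2$.
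\end{prop}

\begin{proof}
Fix a Cartan subalgebra $\mathfrak h$ of $\g\otimes\overline F$. Let $h_i\in\mathfrak h$ be conjugate to the semisimple part of $X_i$. We may assume that for each root $\alpha$ the sequence $|\alpha(h_i)|$ is either bounded or tends to infinity. The roots of the first kind are the roots lying in a $\mathbf Q$-subspace, so they are the roots of a Levi subalgebra $\mathfrak l$. Let $k$ be the number of remaining roots.

For large $i$, write $\g=\m_i\oplus\q_i$, where $\m_i$ and $\q_i$ are the sums of the generalized eigenspaces of $\ad X_i$ for the bounded and the unbounded eigenvalues. This decomposition is orthogonal and defined over $F$. The algebra $\m_i$ contains $X_i$ and is conjugate to $\mathfrak l$ over $\overline F$. Let $P_i$ be the projection onto $\q_i$ along $\m_i$, and put $d_i=\det(\ad X_i|\q_i)$. Then $|d_i|\asymp\Delta(X_i)^2$.

We claim that $(P_i)$ is bounded. We may assume $k\ge1$. Since $X_i$ is $c$-new, the operators $B_i=d_i^{-1}\bigwedge^k\ad X_i$ are bounded. The operator $B_i$ is the identity on the line $\bigwedge^k\q_i$. For large $i$, its eigenvalues on the kernel of $\bigwedge^kP_i$ have absolute value less than $1$. Let $f_i$ be its characteristic polynomial on that kernel. Then $f_i$ has coefficients in $\ri$, the value $f_i(1)$ is a unit, and
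\[
{\textstyle\bigwedge^k}P_i=f_i(B_i)/f_i(1).
\]
So $\bigwedge^kP_i$ is bounded. In a basis of $L$ extending a basis of $L\cap\q_i$, each entry of $P_i$ is zero or, up to sign, a $k\times k$ minor of $P_i$. The claim follows.

The $P_i$ lie in a single $G(\overline F)$-orbit in $\End\g$. This orbit is Zariski closed, because its stabilizers contain maximal tori. So a subsequence converges to an $F$-point $P$ of the orbit. The kernel of $P$ is the Lie algebra $\m$ of a twisted Levi subgroup. The orbit map is a submersion, so $P_i$ is $K_0$-conjugate to $P$ for large $i$. Thus we may assume $\m_i=\m$ and $\q_i=\q$.

Write $X_i=\beta_i+Y_i$ with $\beta_i\in\z$ and $Y_i\in[\m,\m]$. Restricting $\bigwedge^{k+1}\ad X_i$ to $\bigwedge^k\q\otimes\m$, we obtain
\[
|d_i|\,\|\ad Y_i|\m\|\ll H(X_i)\ll|d_i| .
\]
Hence $(Y_i)$ is bounded. As $\ad Y_i$ commutes with $\ad X_i$, the remaining assertions follow.
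\end{proof}

\begin{cor}\label{cor:cartan}
Fix $c\ge1$.

(i) There are Cartan subalgebras $\ft_1,\dots,\ft_s$ of $\g$ and a bounded set $B\subset\g$ with the following property. Every $c$-new $X$ is $K_0$-conjugate to an element of $\beta+B$, for some $j$ and some $\beta\in\ft_j$.

(ii) There is $\rho>0$ with the following property. For $X$ and $\beta$ as in (i) and any $X'\in X+\Lambda$, each open disc of radius $\rho$ in $\overline F$ contains equally many eigenvalues of $\ad X'$ and of $\ad\beta$.
\end{cor}

\begin{proof}
(i) There are finitely many $G$-classes of Cartan subalgebras, and so countably many $K_0$-classes. Let $\ft_1,\ft_2,\dots$ represent the latter. If (i) fails, there are $c$-new elements $X_i$ outside $\Ad(K_0)(\ft_1\cup\dots\cup\ft_i)+\p^{-i}\Lambda$. This contradicts Proposition~\ref{prop:structure}, since $\z$ lies in a Cartan subalgebra.

(ii) We may assume $X'\in\beta+B+\Lambda$. In a fixed eigenbasis for $\ft_j$, we have $\ad X'=\operatorname{diag}(b_k)+E$, where the $b_k$ are the eigenvalues of $\ad\beta$. Choose $y\in F$, independently of $X'$, so that all entries of $E$ have absolute value less than $\rho=|y|$. Let $x\in\overline F$, and consider the matrix $x+yT-\ad X'$ in a variable $T$. Divide its $k$-th row by $y$ if $|x-b_k|<\rho$, and by $x-b_k$ otherwise. The result is integral. Its reduction is diagonal, with entry $T$ in the first case and an entry with constant term $1$ in the second. So the number of roots of its determinant with $|T|<1$ is the number of $k$ with $|x-b_k|<\rho$.
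\end{proof}

\section{Level lowering}\label{sec:lower}

In this section we show that a balanced function is controlled by its values at the $c$-new elements, once $c$ is large. Consider the rational representation $V=\bigoplus_{j\ge0}\End(\bigwedge^j\g)$ of $G$, with the maximum norm. The map
\[
w:\g\to V,\qquad w(X)=({\textstyle\bigwedge^j}\ad X)_{j\ge0}
\]
is equivariant, and $\|w(X)\|=H(X)$.

\begin{lem}\label{lem:w}
If $\|\ad E\|\le1$, then $\|w(X+E)-w(X)\|\le\|\ad E\|\,H(X)$. For any $z\in\g$, we have $\|z\cdot w(X)\|\le\|\ad[z,X]\|\,H(X)$.
\end{lem}

\begin{proof}
The difference between a minor of $\ad(X+E)$ and the same minor of $\ad X$ is a signed sum of products of a minor of $\ad X$ and a non-empty minor of $\ad E$. This gives the first inequality. The second follows by differentiating in the direction $[z,X]$.
\end{proof}

We use Kempf's theorem \cite[\S\S3--4]{Ke} in the following form. Suppose that $0\ne u\in V$ and that all homogeneous invariant polynomials of positive degree vanish at $u$. Then there is a cocharacter $\lambda$ of $G$ over $F$ such that $u$ has only positive $\lambda$-weights, and such that the stabilizer of $u$ lies in the parabolic subgroup $P_\lambda$. Here the Lie algebra $\mathfrak p_\lambda$ is the sum of the non-negative weight spaces in $\g$.

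\begin{prop}\label{prop:lower}
There are $c\ge1$ and $\tau\in F^\times$ with the following property. If $X$ is not $c$-new, then there is $g\in G$ such that

(a) $X+\Lambda+g\Lambda\subset\Ad(K_0)X+\Lambda$;

(b) $H(\tau g^{-1}X')<H(\tau X)$ for all $X'\in X+\Lambda+g\Lambda$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the unit sphere of $V$. To each $u\in\Sigma$ we attach a neighborhood $\mathcal U_u$ of $u$ in $\Sigma$. We then examine the elements $X$ with $w(\tau X)\in F^\times\mathcal U_u$, where $|\tau|\le1$.

\emph{Case 1: $f(u)\neq0$ for some homogeneous invariant $f$ of degree $d>0$.} Let $\mathcal U_u$ be the set where $|f|=|f(u)|$. Let $h\in\mathfrak h$ be conjugate to the semisimple part of $\tau X$, with $\mathfrak h$ as in section~\ref{sec:new}. The polynomial $f\circ w$ is invariant, and $\ad h$ is diagonal in a fixed basis. Therefore
\[
|f(u)|\,H(\tau X)^d=|f(w(\tau X))|=|f(w(h))|\ll\Delta(\tau X)^{2d}\le\Delta(X)^{2d}.
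\]
Since $H(X)\le|\tau|^{-\dim\g}H(\tau X)$, the element $X$ is $c$-new for some $c$ depending only on $u$ and $\tau$.

\emph{Case 2: there is no such $f$.} Let $\lambda$ be given by Kempf's theorem. Its two properties persist under conjugation by $P_\lambda$. By the Iwasawa decomposition, $P_\lambda$ contains $kSk^{-1}$ for some $k\in K$. So we may assume that $\lambda$ takes values in $kSk^{-1}$, and then $L$ is graded by $\lambda$. Put $g=\lambda(\p^{-N})$, with $N>0$ so large that $\|g^{-1}u\|<1$. Note that $g^{-1}(L\cap\mathfrak p_\lambda)\subset L$.

Choose $e\ge0$ with $g\Lambda\subset\p^{-e}\Lambda$. Then choose $0<\varepsilon<1$ such that
\begin{align}
&\|g^{-1}u'\|<1\quad\text{whenever }\|u'-u\|\le\varepsilon,\label{eq:e1}\\
&z\in gL\quad\text{whenever }z\in L\text{ and }\|z\cdot u\|\le\varepsilon.\label{eq:e2}
\end{align}
Condition (\ref{eq:e2}) can be met because the kernel of $z\mapsto z\cdot u$ lies in $\mathfrak p_\lambda$. Thus the part of $z$ of negative weight has norm $\ll\|z\cdot u\|$, while the rest of $z$ lies in $L\cap\mathfrak p_\lambda\subset gL$. Let $\mathcal U_u=\{u'\mid\|u'-u\|\le\varepsilon\}$.

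Suppose that $\tau$ is so small that $\|\ad\tau E\|\le\varepsilon$ for all $E\in\p^{-e}\Lambda$. Suppose also that $u'=a^{-1}w(\tau X)\in\mathcal U_u$, so that $|a|=H(\tau X)$. We check (a) and (b).

If $X'\in X+\Lambda+g\Lambda$, then $a^{-1}w(\tau X')\in\mathcal U_u$ by Lemma~\ref{lem:w}. So (\ref{eq:e1}) gives (b).

Next let $z\in L$ satisfy $[z,X]\in\p^{-e}\Lambda$. Lemma~\ref{lem:w} gives $\|z\cdot u'\|\le\varepsilon$. Since $z$ acts on $V$ with norm at most $1$, we get $\|z\cdot u\|\le\varepsilon$, and so $z\in gL$. These $z$ form the dual of the lattice $\Lambda+[\p^eL,X]$. Hence
\[
g\Lambda\subset\Lambda+[\p^eL,X].
\]
Given $E\in\Lambda+g\Lambda$, choose $y\in\p^eL$ with $[y,X]\in E+\Lambda$. Then $[y,X]\in\p^{-e}\Lambda$, so $(\ad y)^jX/j!\in\Lambda$ for all $j\ge2$ by (\ref{eq:fact}). Therefore $\Ad(\exp y)X\in X+E+\Lambda$. This proves (a).

Finally, finitely many of the $\mathcal U_u$ cover the compact set $\Sigma$. Choose $\tau$ small enough for those in Case 2, and then $c$ large enough for those in Case 1.
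\end{proof}

We fix such $c$ and $\tau$ from now on. We call the $c$-new elements \emph{new}, and the others \emph{old}.

\begin{cor}[Maximum principle]\label{cor:max}
If a balanced function $f$ satisfies $f(X)\le0$ for all new $X$, then $f\le0$ on $\g$. In particular, every irreducible $\pi$ contains $\sigma_X$ for some new $X$.
\end{cor}

\begin{proof}
We use induction on $H(\tau X)\in\{1,q,q^2,\dots\}$. Let $X$ be old and let $g$ be as in Proposition~\ref{prop:lower}. By (a), $f$ is constant on $X+\Lambda+g\Lambda$. Since $f$ is balanced, $f(X)$ is the average of $f(g^{-1}X')$ over $X'$ in this set. By (b) and the induction hypothesis, $f(X)\le0$. For the last assertion take $f=m_\pi$, which is non-negative and not identically zero.
\end{proof}

\section{Hecke algebras}\label{sec:hecke}

Throughout this section we fix a twisted Levi subgroup $M$, a bounded set $B\subset\m$, and a sequence $\beta_i\in\z$ such that all eigenvalues of $\ad\beta_i$ on $\q$ tend to infinity. We write $\beta=\beta_i$ and assume that $i$ is large. \emph{Constants, and sets that we call fixed, do not depend on $i$.} Our aim is the following result.

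\begin{prop}\label{prop:hecke}
There is a small lattice $\fj\subset L$ with $B\subset\fj^\perp$ such that $\theta(\exp z)=\psi(\langle\beta,z\rangle)$ is a character of $J=\exp\fj$ with the following properties. Let $\pi$ be an irreducible representation of $G$, and let $\pi^\theta$ be the subspace on which $J$ acts by $\theta$.

(i) $\dim\pi^\theta\ll1$.

(ii) If $\pi$ is supercuspidal and $v\in\pi^\theta$, then the support of $g\mapsto(\pi(g)v,v)$ lies in a fixed compact set and has volume $\ll|\det(\ad\beta|\q)|^{-1/2}$.
\end{prop}

In (ii), $(\ ,\ )$ is an invariant inner product.

\subsection{The character $\theta$}
Let $A$ be a maximal split torus of $M$, and let $K_M$ be as in section~\ref{sec:pre}. Group the weights of the connected center of $M$ on $\q\otimes\overline F$ into orbits under the Galois group and negation. This gives an $M$-stable orthogonal decomposition $\q=\q_1\oplus\dots\oplus\q_t$ over $F$. All eigenvalues of $\ad\beta$ on $\q_k$ have the same absolute value $a_k$. Put $n_k=\lceil\frac12\log_qa_k\rceil$, so that $n_k\to\infty$.

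Since $\z$ acts diagonally in a fixed basis, the operator $\p^{2n_k}\ad\beta$ on $\q_k$ is bounded, and so is its inverse. If $[\q_j,\q_k]$ has a non-zero component in $\q_l$, then $a_l\le\max(a_j,a_k)$, and hence
\begin{equation}\label{eq:n}
n_j+n_k\ge n_l+\min(n_j,n_k).
\end{equation}

Fix $K_M$-stable lattices $\Gamma_0\subset\m$ and $\Gamma_k\subset\q_k$ graded by $A$. For constants $c_0,c_1$ to be chosen, put
\begin{gather*}
Q=\bigoplus_{k=1}^t\p^{n_k+c_1}\Gamma_k,\qquad Q^+=\{z\in\q\mid\langle[\beta,z],Q\rangle\subset\ri\},\\
\fj=\p^{c_0}\Gamma_0\oplus Q,\qquad\fj^+=\p^{c_0}\Gamma_0\oplus Q^+ .
\end{gather*}
The bounds on $\ad\beta$ give $\p^{c_2-2c_1}Q\subset Q^+\subset\p^{-c_2-2c_1}Q$, with $c_2$ independent of $i$ and $c_1$. We first fix $c_1$ so that $Q\subset2Q^+$. Then $[\fj^+:\fj]\ll1$. We next fix $c_0$ so large that $B\subset\fj^\perp$ and that, for large $i$,
\begin{equation}\label{eq:br}
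\fj^+\subset L,\qquad[\fj^+,\fj^+]\subset\p^b\fj .
\end{equation}
For brackets with an entry in $\p^{c_0}\Gamma_0$, the second inclusion holds for large $c_0$ because $\m$ preserves $\m$ and each $\q_k$. For brackets of two elements of $Q^+$, it then holds for large $i$ by (\ref{eq:n}), since $n_k\to\infty$.

Put $J=\exp\fj$ and $J^+=\exp\fj^+$. As $\beta$ commutes with $\m$, we have
\[
\langle\beta,[\fj^+,\fj]\rangle\subset\ri,\qquad\langle\beta,[\fj,\fj]\rangle\subset2\ri .
\]
The second inclusion and (\ref{eq:bch}) show that $\theta$ is a character. For $y\in\fj^+$ and $z\in\fj$ we have $\Ad(\exp y)z\in z+[\fj^+,\fj]$, by (\ref{eq:br}) and (\ref{eq:fact}). So $J^+$ normalizes $J$ and $\theta$. The group $K_M$ normalizes $J$, $J^+$ and $\theta$. Thus the compact group $K'=K_MJ^+$ normalizes $(J,\theta)$. Since $J$ contains the fixed open subgroup $\exp(\p^{c_0}\Gamma_0)$ of $M$,
\begin{equation}\label{eq:vol}
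[K':J]\ll1,\qquad\vol J^+\asymp\prod_kq^{-n_k\dim\q_k}\asymp|\det(\ad\beta|\q)|^{-1/2}.
\end{equation}

\begin{lem}\label{lem:conj}
Every element of $\beta+\fj^\perp$ is $J^+$-conjugate to an element of $\beta+(\fj^\perp\cap\m)$.
\end{lem}

\begin{proof}
We have $[\beta,Q^+]=\fj^\perp\cap\q$ by definition, and $[\fj^+,\fj^\perp]\subset\p^b\fj^\perp$ by (\ref{eq:br}) and duality. Let $X=\beta+Y+W$ with $Y\in\fj^\perp\cap\m$ and $W\in\p^s(\fj^\perp\cap\q)$, where $s\ge0$. Choose $z\in\p^sQ^+$ with $[z,\beta]=-W$. Then $[z,X]\in-W+\p^{s+1}\fj^\perp$. By (\ref{eq:fact}),
\[
\Ad(\exp z)X\in\beta+Y+\p^{s+1}\fj^\perp .
\]
We iterate this step and pass to the limit.
\end{proof}

Let $e$ be the projection of $\pi$ onto $\pi^\theta$. For $g\in G$, put $T_g=e\pi(g)e\in\End\pi^\theta$.

\begin{lem}\label{lem:int}
If $T_g\ne0$, then $g\in J^+MJ^+=K'Z_M(A)K'$.
\end{lem}

\begin{proof}
The character $\theta$ agrees with its $g$-conjugate on $\exp(\fj\cap g\fj)$. Hence $\beta-g\beta\in\fj^\perp+g\fj^\perp$. By Lemma~\ref{lem:conj}, after multiplying $g$ on both sides by elements of $J^+$, we have
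\[
g(\beta+Y)=\beta+Y'
\]
with $Y,Y'$ in the fixed lattice $\fj^\perp\cap\m$ of $\m$. The eigenvalues of $\ad(\beta+Y)$ and $\ad(\beta+Y')$ are bounded on $\m$ and large on $\q$. So $g$ normalizes $\m$.

The normalizer of $\m$ acts on $\z$ through a finite group. Projecting the displayed equation to $\z$, we see that $g\beta-\beta$ is bounded. Let $\beta'$ be the average of the orbit of $\beta$ under the powers of $g$. Then $g\beta'=\beta'$, and $\beta'-\beta$ is bounded. Thus $\ad\beta'$ is invertible on $\q$. In characteristic zero the centralizer of a semisimple element of $\g$ is connected, so the centralizer of $\beta'$ is $M$. Hence $g\in M$. The last equality in the lemma is the Cartan decomposition of $M$.
\end{proof}

\subsection{Commuting operators}
Let $\nu:Z_M(A)\to X_*(A)\otimes\mathbf R$ be the homomorphism with $\nu(\lambda(\p))=\lambda$. It is a proper map. Let $\g_\chi$ be the weight spaces of $A$ in $\g$. The non-zero weights cut $X_*(A)\otimes\mathbf R$ into finitely many closed chambers. For each chamber, fix $\lambda_1,\dots,\lambda_l\in X_*(A)$ generating it as a cone, and put $t_k=\lambda_k(\p)$.

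\begin{lem}\label{lem:peel}
For each chamber the operators $T_{t_k}$ commute, and $T_{t_k}^j=T_{t_k^j}$. There is a fixed compact set $\mathcal D\subset Z_M(A)$ such that each $z\in Z_M(A)$ can be written, for some chamber, as $z=t_1^{j_1}\cdots t_l^{j_l}d$ with $j_k\ge0$, $d\in\mathcal D$ and
\[
T_z=T_{t_1}^{j_1}\cdots T_{t_l}^{j_l}T_d .
\]
\end{lem}

\begin{proof}
Let $t=\lambda(\p)$ with $\lambda\in X_*(A)$, and let $z\in Z_M(A)$. We first show that $T_tT_z=T_{tz}$ provided that
\begin{equation}\label{eq:contract}
z^{-1}(\fj\cap\g_\chi)\subset\fj\quad\text{for all $\chi$ with }\langle\chi,\lambda\rangle<0 .
\end{equation}
Factor $J=J_+J_0J_-$ with respect to $\lambda$, and correspondingly $e=e_+e_0e_-$. The character $\theta$ is trivial on $J_\pm$, since $\beta$ has weight zero. We have $tJ_+t^{-1}\subset J_+$, the element $t$ centralizes $J_0$, and $z^{-1}J_-z\subset J_-$ by (\ref{eq:contract}). So in $e\pi(t)e_+e_0e_-\pi(z)e$, the factors $e_+,e_0$ are absorbed on the left and $e_-$ on the right. This gives $T_tT_z=T_{tz}$.

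Condition (\ref{eq:contract}) holds when $z\in A$ and $\nu(z)$ lies in a closed chamber containing $\lambda$. This proves the first assertion.

In general, $z$ preserves each $\m\cap\g_\chi$ and each $\q_k\cap\g_\chi$. Since $Z_M(A)/A$ is compact, $z^{-1}$ has norm $\ll q^{\langle\chi,\nu(z)\rangle}$ on these spaces. So there is a constant $b_0$, independent of the $n_k$, such that $z^{-1}(\fj\cap\g_\chi)\subset\fj$ whenever $\langle\chi,\nu(z)\rangle\le-b_0$.

Now write $\nu(z)=\sum x_k\lambda_k$ with $x_k\ge0$, for a suitable chamber. Suppose that $x_k\ge b_0+1$ for some $k$, and put $z'=t_k^{-1}z$. Each weight has constant sign on the chamber. So $\langle\chi,\lambda_k\rangle<0$ implies $\langle\chi,\nu(z')\rangle\le-b_0$. Hence $T_z=T_{t_k}T_{z'}$. We repeat this until all $x_k$ are less than $b_0+1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hecke}]
(i) Put $m=\dim\pi^\theta$ and assume $m\ge1$. Since $\pi$ is irreducible and admissible, the $T_g$ span $\End\pi^\theta$. By Lemmas~\ref{lem:int} and~\ref{lem:peel}, this algebra is spanned by the products
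\[
\pi(u)\,R\,T_d\,\pi(u')\qquad(u,u'\in K',\ d\in\mathcal D),
\]
where $R$ lies in the commutative algebra generated by the $T_{t_k}$ of one chamber. Up to scalars there are boundedly many operators $\pi(u)$ on $\pi^\theta$, by (\ref{eq:vol}). The same holds for the $T_d$, since $J$ contains a fixed open subgroup of $M$.

A commutative subalgebra of $M_m(\mathbf C)$ with $l$ generators has dimension at most $m^{2-2^{1-l}}$ \cite[Lemma~4.10]{BZ}. So $m^2\ll m^{2-\epsilon}$ for a fixed $\epsilon>0$, and $m\ll1$.

(ii) Matrix coefficients of $\pi$ have compact support. For $\lambda_k\ne0$ we therefore have $T_{t_k}^j=T_{t_k^j}=0$ for large $j$, and hence $T_{t_k}^m=0$. By (i) and Lemma~\ref{lem:peel}, $T_z$ vanishes for $z\in Z_M(A)$ outside a fixed compact set. So $T_g=0$ outside $J^+\mathcal D'J^+$, where $\mathcal D'\subset M$ is a fixed compact set. This lies in $K_0\mathcal D'K_0$.

The set $J^+\mathcal D'J^+$ is a union of boundedly many double cosets $J^+dJ^+$ with $d\in\mathcal D'$. Each $d$ preserves $\m$ and the $\q_k$, so $[\fj^+:\fj^+\cap d\fj^+]\ll1$. Hence each double coset has volume $\ll\vol J^+$, and (\ref{eq:vol}) completes the proof.
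\end{proof}

\section{Main theorems}\label{sec:main}

In this section we bound the multiplicities of new types, and combine the bound with the maximum principle.

\subsection{Multiplicities of new types}
We write $d(\pi)$ for the formal degree of a supercuspidal representation $\pi$.

\begin{thm}\label{thm:mult}
There are a constant $C$ and a compact set $\mathcal C\subset G$ such that the following holds for every new $X$ and every irreducible $\pi$ containing $\sigma_X$.

(i) $[\pi:\sigma_X]\le C$.

(ii) If $\pi$ is supercuspidal, then $d(\pi)\ge C^{-1}\Delta(X)$, and there is a non-zero $v\in\pi$ such that $g\mapsto(\pi(g)v,v)$ is supported in $\mathcal C$.
\end{thm}

\begin{proof}
Otherwise there are pairs $(X_i,\pi_i)$ violating the statement for $C=i$ and $\mathcal C=\{g\mid\|g\|\le i\}$. By Proposition~\ref{prop:structure} we may assume $X_i=\beta_i+Y_i$, with all $Y_i$ in a bounded set $B\subset\m$. Apply Proposition~\ref{prop:hecke}. Then $X_i\in\beta_i+\fj^\perp$, so the function (\ref{eq:howe}) attached to $X_i$ has positive inner product with $\theta$ on $J$. Thus we may choose $\sigma_{X_i}$ to contain $\theta$, and
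\[
1\le[\pi_i:\sigma_{X_i}]\le\dim\pi_i^\theta\ll1 .
\]
If $\pi_i$ is supercuspidal, take a unit vector $v\in\pi_i^\theta$. Its coefficient is supported in a fixed compact set, and
\[
d(\pi_i)^{-1}=\int_G|(\pi_i(g)v,v)|^2\,dg\ll|\det(\ad\beta_i|\q)|^{-1/2}\asymp\Delta(X_i)^{-1}.
\]
For large $i$ this is a contradiction.
\end{proof}

\subsection{Dimensions of fixed vectors}

\begin{thm}\label{thm:dim}
For all irreducible $\pi$ and all $\ell\ge0$, we have $\dim\pi^{K_\ell}\ll q^{\ell\delta}$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:max}, there is a new $X_0$ with $m_\pi(X_0)\ne0$. Let $\rho$ be as in Corollary~\ref{cor:cartan}. Let $U$ be the set of $X\in\g$ such that each eigenvalue of $\ad X$ is at distance less than $\rho$ from some eigenvalue of $\ad X_0$. Define
\[
\varphi=\Delta^{-1}\mathbf 1_U,\qquad\varphi_\Lambda(X)=\int_{X+\Lambda}\varphi .
\]
The function $\varphi$ is bounded and $G$-invariant, so $\varphi_\Lambda$ is balanced.

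Let $X$ be new with $m_\pi(X)\ne0$. Lemma~\ref{lem:m}~(iv) and Corollary~\ref{cor:cartan}~(ii) show that $X+\Lambda\subset U$. For any $X'\in X+\Lambda$ we may take $\sigma_{X'}=\sigma_X$. By Theorem~\ref{thm:mult}, Lemma~\ref{lem:m}~(i) and (\ref{eq:weyl}),
\[
m_\pi(X)\ll H(X')^{-1/2}\le\Delta(X')^{-1}=\varphi(X').
\]
Thus $m_\pi\le C\varphi_\Lambda$ at all new elements, with $C$ independent of $\pi$. By the maximum principle this holds on all of $\g$. Lemma~\ref{lem:m}~(ii) now gives
\[
\dim\pi^{K_\ell}\le C\int_{\p^{-\ell}\Lambda}\varphi(X)\,dX .
\]

Let $\ft=\operatorname{Lie}T$ run over representatives of the finitely many classes of Cartan subalgebras. For regular $Y\in\ft$, put $D(Y)=\det(\ad Y|\g/\ft)$ and
\[
\Phi_\ell(Y)=|D(Y)|^{1/2}\int_{G/T}\mathbf 1_{\p^{-\ell}\Lambda}(gY)\,dg .
\]
The function $\Phi_0$ is bounded, by Harish-Chandra \cite[Theorem~13]{HC1}. Since $D$ is homogeneous of degree $2\delta$, we have $\Phi_\ell(Y)=q^{\ell\delta}\Phi_0(\p^\ell Y)\ll q^{\ell\delta}$. Also $|D|^{1/2}\le\Delta$. The Weyl integration formula therefore yields
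\[
\int_{\p^{-\ell}\Lambda}\varphi\ll\sum_\ft\int_\ft|D(Y)|^{1/2}\varphi(Y)\Phi_\ell(Y)\,dY\ll q^{\ell\delta}\sum_\ft\vol(\ft\cap U).
\]
Choose $r$ linearly independent roots of $\ft$. The set $\ft\cap U$ is covered by at most $(\dim\g)^r$ subsets on which each of these roots varies by less than $\rho$. Hence $\vol(\ft\cap U)\ll1$, independently of $X_0$.
\end{proof}

\subsection{Supercuspidal representations}
Theorem~\ref{thm:B}~(ii) follows from Corollary~\ref{cor:max} and Theorem~\ref{thm:mult}. We turn to the other two parts. The first step of the next proof follows the argument of \cite{FLM} for compactly induced representations.

\begin{thm}\label{thm:psc}
There is $c'$ such that, for all irreducible supercuspidal $\pi$, all $\ell\ge0$ and all $v_1,v_2\in\pi^{K_\ell}$, the coefficient $(\pi(g)v_1,v_2)$ vanishes unless $\|g\|\le q^{c'(\ell+1)}$.
\end{thm}

\begin{proof}
Take $v$ and $\mathcal C$ as in Theorem~\ref{thm:mult}. We may assume that $\mathcal C$ is $K$-bi-invariant. For each simple root $\alpha$ of $S$, let $N_\alpha$ be the unipotent radical of the corresponding standard maximal parabolic subgroup. Fix an open compact subgroup $N_\alpha^\circ$ of $N_\alpha$ containing $N_\alpha\cap\mathcal C$.

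Let $k\in K$ and $v'=\pi(k)v$. The coefficient $(\pi(g)v',v')$ is supported in $\mathcal C$, and its integral over $N_\alpha$ is zero by cuspidality. So its integral over $N^\circ_\alpha$ is zero. This means that $v'$ is orthogonal to all $N_\alpha^\circ$-fixed vectors.

Write $g=k'zk$ with $k,k'\in K$, $z\in Z_G(S)$ and $\nu(z)$ dominant, where $\nu$ is defined as in section~\ref{sec:hecke}. There is a constant $\ell_0$ such that $zN_\alpha^\circ z^{-1}\subset K_\ell$ whenever $\langle\alpha,\nu(z)\rangle\ge\ell+\ell_0$. In that case $\pi(k'z)^{-1}v_2$ is fixed by $N_\alpha^\circ$, and so $(\pi(g)v,v_2)=0$. Hence $(\pi(g)v,v_2)\ne0$ forces $0\le\langle\alpha,\nu(z)\rangle<\ell+\ell_0$ for all simple $\alpha$. This gives $\|g\|\le q^{c''(\ell+1)}$ for a constant $c''$. The same holds with $v_1$ in place of $v_2$.

By Schur orthogonality,
\[
d(\pi)^{-1}(v,v)\,(\pi(g)v_1,v_2)=\int_G(v_1,\pi(g^{-1}h)v)\,(\pi(h)v,v_2)\,dh .
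\]
The integrand vanishes unless both $\|h\|$ and $\|g^{-1}h\|$ are at most $q^{c''(\ell+1)}$. So we may take $c'=2c''$.
\end{proof}

\begin{thm}\label{thm:count}
The number of irreducible supercuspidal $\pi$ with $\pi^{K_\ell}\ne0$ is $O(q^{\ell r})$.
\end{thm}

\begin{proof}
Such a $\pi$ contains $\sigma_X$ for some new $X$. By Lemma~\ref{lem:m}~(ii) and (iv), an element of $X+\Lambda$ is conjugate to an element of $\p^{-\ell}\Lambda$, so its eigenvalues are $O(q^\ell)$. By Corollary~\ref{cor:cartan}, $X$ is $K_0$-conjugate to an element of $\beta+B$ with $\beta\in\ft_j$ and $\|\beta\|\ll q^\ell$. This leaves $O(q^{\ell r})$ possibilities for $\sigma_X$.

Fix one of them. Bessel's inequality in $L^2(G)$, applied to the idempotent of $\sigma_X$, gives
\[
\sum_\pi d(\pi)[\pi:\sigma_X]\le\frac{\dim\sigma_X}{\vol K_0}\ll H(X)^{1/2}\ll\Delta(X),
\]
where $\pi$ runs over the irreducible supercuspidal representations. By Theorem~\ref{thm:mult}~(ii), the sum has $O(1)$ non-zero terms.
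\end{proof}

\subsection{Reductive groups}\label{sub:red}
Now let $G$ be reductive, with center $Z$. Let $G'$ be the group of $F$-points of its derived group, and let $K_\ell\subset G'$ be as above. The integer $\delta$ is the same for $G$ and $G'$. The subgroup $ZG'$ has finite index in $G$. So an irreducible representation of $G$ restricts to $G'$ as a direct sum of at most $[G:ZG']$ irreducible ones, which are supercuspidal if it is. Fix an open compact subgroup $Z_0$ of $Z$ with $Z_0\cap G'=\{1\}$. There is $\ell_1$ such that
\[
K_{\ell+\ell_1}\subset K(\ell),\qquad K(\ell+\ell_1)\subset Z_0K_\ell\qquad(\ell\ge1).
\]

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The upper bound follows from Theorem~\ref{thm:dim} by restriction to $G'$.

For the lower bound, fix a regular semisimple $X\in\Lambda$ and put $\sigma=\sigma_{\p^{-\ell}X}$. This type is trivial on $K_\ell$ by (\ref{eq:howe}). By Lemma~\ref{lem:m}~(i) and (\ref{eq:weyl}),
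\[
\dim\sigma\gg\Delta(\p^{-\ell}X)\gg q^{\ell\delta}.
\]
Extend $\sigma$ trivially to the open subgroup $Z_0K_0$ of $G$. Its compact induction to $G$ is finitely generated, so it has an irreducible quotient, and this quotient contains $\sigma$. Hence $N(\ell+\ell_1)\gg q^{\ell\delta}$. The remaining levels are covered by $N(\ell)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (ii) was proved above, and part (iii) follows from Theorem~\ref{thm:count}. For (i), let $f$ be a $K(\ell)$-bi-invariant supercuspidal matrix coefficient. Let $\gamma$ run over a fixed set of representatives of $G/ZG'$. The function $g\mapsto f(\gamma g)$ on $G'$ is bi-invariant under $K_{\ell+\ell_2}$ for a constant $\ell_2$. It is therefore a sum of coefficients of $K_{\ell+\ell_2}$-fixed vectors in irreducible supercuspidal representations of $G'$. Theorem~\ref{thm:psc} bounds its support. Since $Z$ acts by a character and does not change $\|g\|$, part (i) follows.
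\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} J.~D. Adler. Refined anisotropic $K$-types and supercuspidal representations. \emph{Pacific J. Math.}, 185:1--32, 1998.

\bibitem{Be} I.~N. Bernstein. All reductive $p$-adic groups are tame. \emph{Funct. Anal. Appl.}, 8:91--93, 1974.

\bibitem{BZ} I.~N. Bernstein and A.~V. Zelevinsky. Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field. \emph{Russian Math. Surveys}, 31(3):1--68, 1976.

\bibitem{BT} F.~Bruhat and J.~Tits. Groupes r\'eductifs sur un corps local. I, II. \emph{Publ. Math. IH\'ES}, 41:5--251, 1972, and 60:5--184, 1984.

\bibitem{BK} C.~J. Bushnell and P.~C. Kutzko. \emph{The admissible dual of $GL(N)$ via compact open subgroups}. Annals of Mathematics Studies 129. Princeton University Press, 1993.

\bibitem{Ca} W.~Casselman. On some results of Atkin and Lehner. \emph{Math. Ann.}, 201:301--314, 1973.

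\bibitem{DGM} R.~Dalal, M.~Gerbelli-Gauthier, and S.~Marshall. Uniform bounds and uncertainty for asymptotics of representations of $p$-adic $\mathrm{GL}_N$. arXiv:2511.11063.

\bibitem{DB} S.~DeBacker. Homogeneity results for invariant distributions of a reductive $p$-adic group. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 35:391--422, 2002.

\bibitem{FLM} T.~Finis, E.~Lapid, and W.~M\"uller. On the degrees of matrix coefficients of intertwining operators. \emph{Pacific J. Math.}, 260:433--456, 2012.

\bibitem{Fi} J.~Fintzen. Types for tame $p$-adic groups. \emph{Ann. of Math. (2)}, 193:303--346, 2021.

\bibitem{HC1} Harish-Chandra. \emph{Harmonic analysis on reductive $p$-adic groups}. Notes by G.~van Dijk. Lecture Notes in Mathematics 162. Springer, 1970.

\bibitem{HC2} Harish-Chandra. \emph{Admissible invariant distributions on reductive $p$-adic groups}. Notes by S.~DeBacker and P.~J. Sally, Jr. University Lecture Series 16. Amer. Math. Soc., 1999.

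\bibitem{HV} G.~Henniart and M.-F. Vign\'eras. Representations of $GL_n(D)$ near the identity. arXiv:2305.06581.

\bibitem{Ho1} R.~Howe. The Fourier transform and germs of characters (case of $GL_n$ over a $p$-adic field). \emph{Math. Ann.}, 208:305--322, 1974.

\bibitem{Ho2} R.~Howe. Kirillov theory for compact $p$-adic groups. \emph{Pacific J. Math.}, 73:365--381, 1977.

\bibitem{Ke} G.~R. Kempf. Instability in invariant theory. \emph{Ann. of Math. (2)}, 108:299--316, 1978.

\bibitem{MS} R.~Meyer and M.~Solleveld. Characters and growth of admissible representations of reductive $p$-adic groups. \emph{J. Inst. Math. Jussieu}, 11:289--331, 2012.

\bibitem{Mi} M.~Miyauchi. On local newforms for unramified $\mathrm U(2,1)$. arXiv:1105.6004.

\bibitem{MP} A.~Moy and G.~Prasad. Unrefined minimal $K$-types for $p$-adic groups. \emph{Invent. Math.}, 116:393--408, 1994.

\bibitem{RS} B.~Roberts and R.~Schmidt. \emph{Local newforms for GSp(4)}. Lecture Notes in Mathematics 1918. Springer, 2007.

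\bibitem{St} S.~Stevens. The supercuspidal representations of $p$-adic classical groups. \emph{Invent. Math.}, 172:289--352, 2008.

\bibitem{Yu} J.-K. Yu. Construction of tame supercuspidal representations. \emph{J. Amer. Math. Soc.}, 14:579--622, 2001.

\end{thebibliography}

\end{document}
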